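\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Zh}{\widehat{\Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Nm}{\operatorname{Nm}}

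\begin{document}
\title{Bounded Hecke rays in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Einsiedler, Fishman and Shapira proved that the Lagrange constants of the integer multiples of a real number are never bounded away from zero. We show that this fails for systems of linear forms: there is a real $4\times4$ matrix for which the Lagrange constants of all nonzero rational multiples exceed one positive constant. We also disprove the asymptotic form of the $p$-adic Littlewood conjecture over every imaginary quadratic field and for every prime $p$. If $p$ does not split, the exceptional set has Hausdorff dimension exactly one, whereas over $\Q$ it has dimension zero. The proof uses strong approximation to steer a trajectory between finitely many compact orbits of quaternion groups.
\end{abstract}
\maketitle

\section{Introduction}
Multiplying a number by an integer moves the associated geodesic to a Hecke neighbour, and multiplying by the powers of a prime moves it along a rational Hecke ray. Several theorems and conjectures in Diophantine approximation assert that these geodesics cannot stay in a common compact set. We construct examples in characteristic zero in which they eventually do.

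We first recall what is known for Laurent series and for real numbers. We then state the results and outline the construction.

\subsection{Multiples and escape of mass}
Throughout, $K$ is $\Q$ or an imaginary quadratic field, $\cO$ is its ring of integers, and $K_\infty$ is $\R$ or $\C$, respectively. For $x\in K_\infty^d$, let $|x|$ be the supremum norm and $\|x\|$ the distance from $x$ to $\cO^d$.

\begin{definition}
The \emph{Lagrange constant} of $\Theta\in\Mat_d(K_\infty)$ is
\[
c_K(\Theta):=\liminf_{q\in\cO^d,\ |q|\to\infty}|q|\,\|\Theta q\|\,.
\]
\end{definition}

For a real irrational $\alpha$, the constant $c_\Q(\alpha)$ is comparable to the reciprocal of the upper limit of its partial quotients. The $p$-adic Littlewood conjecture of de Mathan and Teuli\'e \cite{dMT} predicts that every real $\alpha$ satisfies
\begin{equation}\label{eq:plc}
\inf_{k\geq0}\ \inf_{q\neq0}\ |q|\,\|p^k\alpha q\|=0\,.
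\end{equation}
Its \emph{asymptotic form}, which is called the $B$-variant in \cite{VV}, is the stronger assertion
\begin{equation}\label{eq:aplc}
\inf_{k\geq0}c_K\left(p^k\alpha\right)=0\,.
\end{equation}
In \eqref{eq:aplc} one looks at the tail of the continued fraction first and lets the multiplier grow afterwards. Escape of mass is studied with the same order of limits.

For quadratic Laurent series over a finite field, the analogue of \eqref{eq:aplc} holds \cite{dMT}, and a positive part of the mass escapes \cite{KPS}. Nesharim, Shapira and Soffer Aranov \cite{NSS} showed that the escape need not be full. For general Laurent series even the analogue of \eqref{eq:plc} is false. This was proved by Adiceam, Nesharim and Lunnon \cite{ANL} in characteristic three, and by Lai and Sprang \cite{LS} in every odd characteristic.

For real numbers the known results all point to rigidity. If $\alpha$ is quadratic, the periods of $p^k\alpha$ equidistribute \cite{AS}. Einsiedler and Kleinbock \cite{EK} proved that the exceptions to \eqref{eq:plc} have Hausdorff dimension zero, and Aka and Gonen Cohen \cite{AG} proved the same for \eqref{eq:aplc}. If all multipliers are allowed there are no exceptions: solving a problem of Boshernitzan, Einsiedler, Fishman and Shapira \cite[Theorem 1.11]{EFS} proved that
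\begin{equation}\label{eq:efs}
\inf_{n\geq1}c_\Q(n\alpha)=0\qquad\text{for every }\alpha\in\R\,.
\end{equation}

\subsection{The main theorems}
Our main result is that \eqref{eq:efs} does not extend to matrices.

\begin{theorem}\label{thm:main}
There exist $\Theta\in\Mat_4(\R)$ and $c>0$ such that
\[
c_\Q(r\Theta)\geq c\qquad\text{for every }r\in\Q^\times.
\]
\end{theorem}

So the trajectories of all the multiples $r\Theta$ in $\SL_8(\R)/\SL_8(\Z)$ eventually stay in one compact set. No mass escapes, and there is no equidistribution either.

The same phenomenon occurs for single complex numbers, with half of the primes. For a set of primes $\cP$, let $\langle\cP\rangle$ be the subgroup of $\Q^\times$ it generates.

\begin{theorem}\label{thm:complex}
Let $K$ be an imaginary quadratic field.
\begin{enumerate}
\item If $\cP$ is the set of primes which split in a given real quadratic field, then
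\[
\dim_H\Big\{\alpha\in\C\,:\,\inf_{r\in\langle\cP\rangle}c_K(r\alpha)>0\Big\}=1\,.
\]
\item For every prime $p$, the set $\cE_p$ of $\alpha\in\C$ which violate \eqref{eq:aplc} satisfies $\dim_H\cE_p\geq1$. Equality holds if $p$ does not split in $K$.
\end{enumerate}
\end{theorem}

For one prime the construction is fast enough to bound the product in \eqref{eq:plc} from below on an open cone of pairs $(k,\log|q|)$.

\begin{theorem}\label{thm:cone}
For every imaginary quadratic field $K$ and every prime $p$ there exist $\alpha\in\C$ and $c,\varepsilon>0$ such that
\[
|q|\,\|p^k\alpha q\|\geq c\qquad\text{for all }q\in\cO\setminus\{0\}\text{ and }k\geq0\text{ with }p^k\leq|q|^{\varepsilon}.
\]
\end{theorem}

Writing multiplication by $\alpha$ in a basis of $\cO$ turns these complex examples into real $2\times2$ matrices with the corresponding properties over $\Q$.

\begin{remark}
We do not disprove \eqref{eq:plc} itself in any setting, since we cannot remove the restriction $p^k\leq|q|^\varepsilon$. The conjecture for real numbers and its analogue over finite fields of characteristic two are not settled here. We also do not know whether Theorem~\ref{thm:main} holds for matrices of size $2$ or $3$.
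\end{remark}

\subsection{The construction}
The plan is as follows:
\begin{itemize}
\item We fix finitely many forms which have no rational zeros, but which all vanish on the same pair of complementary subspaces over $\R$ and over each relevant $\Q_p$.
\item We build a trajectory which follows the compact orbits of their symmetry groups, one after the other.
\item Together these groups generate a Zariski dense group. We use this to bring the two rational coordinate subspaces ever closer to the chosen $p$-adic ones, without losing the precision already gained.
\end{itemize}

Several ingredients are known. The fact that zeros of anisotropic Hermitian forms are badly approximable is due to Bosma and Gruenewald \cite{BG} and to Hines \cite{Hi}. Joining orbit segments by mixing and shadowing is classical, and mixing is applied to Lagrange constants of matrices in \cite{Kl}. Bounded inhomogeneous orbits of real diagonal groups of higher rank were recently constructed, in a different way, by Wang and Wei \cite{WW}. The additional difficulty in our problem is that the Hecke rays are prescribed and rational. The third step deals with it.

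\subsection{Structure of the paper}
Section~\ref{sec:config} defines the families of forms and reduces the Diophantine inequalities to congruences. Section~\ref{sec:steering} solves these congruences and proves Theorem~\ref{thm:main}. Theorems~\ref{thm:complex} and~\ref{thm:cone} are proved in Section~\ref{sec:complex}.

\section{Anisotropic configurations}\label{sec:config}

\subsection{Motivational picture}
Take $K=\Q(i)$ and $|\alpha|^2=3$. The form $|b|^2-3|q|^2$ takes nonzero integer values on $\cO^2\setminus\{0\}$, and near the line $b=\alpha q$ it is at most a constant times $|q|\,|\alpha q-b|$. Hence $c_K(\alpha)>0$.

To get the same bound for $n\alpha$, we would like the value at $(b,nq)$ to be divisible by $n$. That is, the form should vanish modulo $n$ on the rational line $q=0$. No anisotropic form does this for infinitely many $n$. We therefore change the form as $|q|$ grows, keeping its discriminant bounded, so that it vanishes on this line modulo larger and larger integers.

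\subsection{Configurations and moves}
Fix $d\geq1$ and put $m=d[K:\Q]$. Let $G$ be the $\Q$-group obtained from $\SL_{2d}$ over $K$ by restriction of scalars. Thus $G(\Z)=\SL_{2d}(\cO)$ and $G(\Zh)=\prod_p\SL_{2d}(\cO\otimes\Z_p)$. A \emph{form} is a homogeneous polynomial of degree $2m$ on the $\Q$-vector space $K^{2d}$, with integer coefficients in a $\Z$-basis of $\cO^{2d}$.

\begin{definition}\label{def:config}
Let $\cP$ be a set of primes. A \emph{configuration for $\cP$} consists of idempotents $\pi_\nu\in\Mat_{2d}(\Q_\nu)$ of rank $d$, for $\nu\in\cP\cup\{\infty\}$, and of finitely many pairs of a $\Q$-subgroup $H_i\leq G$ and a form $N_i$. We require that $\pi_p\in\Mat_{2d}(\Z_p)$ for all but finitely many $p\in\cP$, and that:
\begin{enumerate}
\item[(C1)] Each $N_i$ is $H_i$-invariant and has no zero in $K^{2d}\setminus\{0\}$.
\item[(C2)] For all $i$ and $\nu$, and all $x,y\in\Q_\nu$,
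\[
N_i\circ\big(x\pi_\nu+y(I-\pi_\nu)\big)=(xy)^mN_i\,.
\]
\item[(C3)] Each $H_i$ is the norm one group of a quaternion algebra over a totally real field, split at all real places, and $H_i(\R)$ contains
\[
a_t:=e^{t}\pi_\infty+e^{-t}(I-\pi_\infty)\qquad\text{for all }t\in\R\,.
\]
\item[(C4)] The groups $H_i$ generate $G$ as an algebraic group.
\end{enumerate}
\end{definition}

\begin{convention}
Given a configuration, $V^+$ and $V^-$ denote the image and the kernel of $\pi_\infty$ in $K_\infty^{2d}$. For a matrix $X$ of size $2d$, we write $|X|$ for its Hilbert--Schmidt norm with respect to an inner product which makes $V^+$ and $V^-$ orthogonal. We put $\Lambda_i=H_i(\Q)\cap G(\Z)$ and
\begin{gather*}
\Lambda_i(n)=\{\gamma\in\Lambda_i:\gamma\equiv I\bmod n\}\,,\\
B_i(\delta)=\{\sigma\in H_i(\R):|\sigma^{\pm1}-I|\leq\delta\}\,.
\end{gather*}
\end{convention}

\begin{definition}
Let $\delta>0$ and $T\geq1$. A \emph{$(\delta,T)$-move of type $i$} is an element of $\Lambda_i\cap B_i(\delta)a_TB_i(\delta)$. An \emph{itinerary} is a sequence of $(\delta_j,T_j)$-moves
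\[
\gamma_j=\sigma_ja_{T_j}\sigma_j'\qquad(j\geq1)
\]
of arbitrary types. Its \emph{error} is $\sum_j\delta_j$. We write $\Gamma_j=\gamma_1\cdots\gamma_j$ and $S_j=T_1+\dots+T_j$, with $\Gamma_0=I$ and $S_0=0$.
\end{definition}

An itinerary with a small error is shadowed by a trajectory.

\begin{lemma}\label{lem:shadow}
Consider an itinerary with error $\delta\leq1/12$. There are matrices $h(s)\in\GL_{2d}(K_\infty)$, $s\geq0$, with $|h(s)-I|\leq4\delta$, such that $g:=h(0)\sigma_1^{-1}$ satisfies
\begin{equation}\label{eq:shadow}
a_{-s}\,g=h(s)\,a_{S_j-s}\,\sigma_{j+1}^{-1}\Gamma_j^{-1}\qquad\text{whenever }S_j\leq s<S_{j+1}\,.
\end{equation}
\end{lemma}

\begin{proof}
Put $x_j=\sigma_{j+1}^{-1}\Gamma_j^{-1}$ and $\epsilon_j=(\sigma_j'\sigma_{j+1})^{-1}$. Then
\begin{equation}\label{eq:xj}
x_j=\epsilon_ja_{-T_j}x_{j-1}\,,\qquad \eta:=\sum_{j\geq1}|I-\epsilon_j|\leq3\delta\leq\tfrac14\,.
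\end{equation}
For a matrix $X$, write $A_tX=a_{-t}Xa_t$, $X'=(I-\pi_\infty)X\pi_\infty$ and $X''=X-X'$. We have $|A_tX''|\leq|X|$ for $t\geq0$, and $|A_tX'|\leq|X|$ for $t\leq0$.

Given a bounded sequence of matrices $(h_j)_{j\geq1}$, put $X_j=h_j(I-\epsilon_j)$ and
\[
h(s)=I+\sum_{j\geq1,\ S_j\leq s}A_{s-S_j}X_j''-\sum_{j\geq1,\ S_j>s}A_{s-S_j}X_j'\,.
\]
The map $(h_j)\mapsto(h(S_j))$ is $\eta$-Lipschitz in the supremum norm. Take its fixed point. Then $\rho=\sup_s|h(s)-I|$ satisfies $\rho\leq\sum_j|X_j|\leq(1+\rho)\eta$. So $\rho\leq4\delta\leq1/3$, and in particular every $h(s)$ is invertible.

By the definition of $h$,
\[
h(S_j)-A_{T_j}h(S_{j-1})=X_j=h(S_j)(I-\epsilon_j)\,,
\]
that is, $h(S_j)\epsilon_j=A_{T_j}h(S_{j-1})$. With \eqref{eq:xj}, induction gives $h(S_j)x_j=a_{-S_j}g$. Finally, $h(s)=A_{s-S_j}h(S_j)$ for $S_j\leq s<S_{j+1}$, and \eqref{eq:shadow} follows.
\end{proof}

\subsection{From congruences to inequalities}
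Let $\pi_0=\diag(I_d,0)$. For $p\in\cP$ choose $\kappa_p\in\SL_{2d}(\Q_p)$ with
\begin{equation}\label{eq:kappa}
\kappa_p\pi_p\kappa_p^{-1}=\pi_0\,,
\end{equation}
taking $\kappa_p\in\SL_{2d}(\Z_p)$ whenever $\pi_p$ is integral. For $p\notin\cP$ put $\kappa_p=I$. Then $\kappa=(\kappa_p)$ is a point of $G$ over the finite adeles. Call a subspace of $K_\infty^{2d}$ a \emph{graph} if it equals $\{(\Theta y,y):y\in K_\infty^d\}$ for some $\Theta\in\Mat_d(K_\infty)$.

\begin{lemma}\label{lem:base}
For every open subgroup $U\leq G(\Zh)$ there is $g_0\in G(\Q)$ such that $\xi:=g_0^{-1}\kappa$ lies in $U$ and $g_0V^+$ is a graph.
\end{lemma}

\begin{proof}
By strong approximation for $\SL_{2d}$, the set $G(\Q)\cap\kappa U$ is nonempty. It is a coset of a finite index subgroup of $G(\Z)$, so it is Zariski dense. The requirement that $g_0V^+$ be a graph is a nonempty Zariski open condition on $G(\R)$.
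\end{proof}

\begin{proposition}\label{prop:criterion}
Fix a configuration for $\cP$, and $g_0$ and $\xi$ as in Lemma~\ref{lem:base}. There are $\delta_0\in(0,1/12]$ and $c\in(0,1)$ with the following property. For every itinerary with error at most $\delta_0$, the space $g_0g^{-1}V^+$ is the graph of a matrix $\Theta$. Moreover, let $u,v\in\langle\cP\rangle$ be positive integers, let $q\in\cO^d\setminus\{0\}$, and put
\begin{equation}\label{eq:time}
s=\log\left(c^{-1}|q|\sqrt{u/v}\right).
\end{equation}
If $S_j\leq s<S_{j+1}$ and $\Gamma_j\equiv\xi\bmod uv$, then
\[
|q|\,\left\|\tfrac uv\Theta q\right\|\geq c^2\,.
\]
\end{proposition}

\begin{proof}
If $\delta_0$ is small then $g$ is close to $I$. So $g_0g^{-1}V^+$ is a graph, and $\Theta$ lies in a fixed bounded set. Take $b\in\cO^d$, let $i$ be the type of $\gamma_{j+1}$, and put
\[
w=(vb,uq)\,,\qquad z=\Gamma_j^{-1}g_0^{-1}w\in K^{2d}\setminus\{0\}\,.
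\]
We estimate the rational number $N_i(z)$ in two ways.

\medskip\noindent\emph{The finite places.}
Let $L_p=\cO^{2d}\otimes\Z_p$. Fix a positive integer $D$ such that $D\kappa_p^{-1}$ and $D\pi_p$ are integral for every $p\in\cP$. For every prime $p$ we have $g_0^{-1}=\xi_p\kappa_p^{-1}$. The congruence therefore gives
\[
z\in\kappa_p^{-1}w+uvD^{-1}L_p\,.
\]
For $p\in\cP$, this and \eqref{eq:kappa} show that $\pi_pz\in vD^{-2}L_p$ and $(I-\pi_p)z\in uD^{-2}L_p$. Hence $z=(v\pi_p+u(I-\pi_p))z'$ with $z'\in D^{-2}L_p$, and (C2) gives
\[
N_i(z)\in(uv)^mD^{-4m}\Z_p\,.
\]
The same holds for $p\notin\cP$, since then $uv$ is a unit. By (C1) we have $N_i(z)\neq0$, so
\begin{equation}\label{eq:lower}
|N_i(z)|\geq(uv)^mD^{-4m}\,.
\end{equation}

\medskip\noindent\emph{The infinite place.}
The element $a_{S_j-s}\sigma_{j+1}^{-1}$ lies in $H_i(\R)$ and preserves $N_i$. By \eqref{eq:shadow},
\begin{equation}\label{eq:upper}
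|N_i(z)|=\left|N_i\left(h(s)^{-1}a_{-s}gg_0^{-1}w\right)\right|\ll\left|a_{-s}gg_0^{-1}w\right|^{2m}.
\end{equation}
Write $w=(u\Theta q,uq)+(vb-u\Theta q,0)$. The matrix $gg_0^{-1}$ maps the first summand into $V^+$, so
\[
\left|a_{-s}gg_0^{-1}w\right|\ll e^{-s}u|q|+e^s|u\Theta q-vb|\,.
\]

Together with \eqref{eq:lower} and \eqref{eq:upper}, this gives
\[
e^{-s}u|q|+e^s|u\Theta q-vb|\geq2c\sqrt{uv}\,,
\]
where $c\in(0,1)$ depends only on the configuration, $\kappa$ and $g_0$. So far $s$ could be any point of $[S_j,S_{j+1})$. With the choice \eqref{eq:time}, the first term equals $c\sqrt{uv}$, so the second is at least as large. Multiplying the two terms gives $|q|\,|\frac uv\Theta q-b|\geq c^2$.
\end{proof}

\section{Steering the trajectory}\label{sec:steering}
In this section we find an itinerary for which $\Gamma_j\to\xi$ in $G(\Zh)$. We then construct a configuration for the set of all primes.

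\subsection{Solving the congruences}
Fix a configuration. Every congruence class contains a move with a small error.

\begin{lemma}\label{lem:mixing}
For all $i$, $n\geq1$, $\lambda\in\Lambda_i$ and $\delta>0$, the coset $\lambda\Lambda_i(n)$ contains a $(\delta,T)$-move of type $i$ for some $T\geq1$.
\end{lemma}

\begin{proof}
By (C3), the group $H_i(\R)$ is a product of copies of $\SL_2(\R)$, and $\Lambda_i(n)$ is an irreducible lattice in it. By Moore's theorem \cite{Mo}, the unbounded flow $a_t$ is mixing on $H_i(\R)/\Lambda_i(n)$. So for large $T$ there are $\sigma,\sigma'\in B_i(\delta)$ with
$a_T\sigma'\lambda^{-1}\Lambda_i(n)=\sigma^{-1}\Lambda_i(n)$.
Then $\sigma a_T\sigma'\in\Lambda_i(n)\lambda=\lambda\Lambda_i(n)$.
\end{proof}

We use the following strong approximation theorem \cite{MVW,We,No}.

\begin{theorem}\label{thm:sa}
Let $G$ be a simply connected, $\Q$-almost simple algebraic group over $\Q$. A finitely generated Zariski dense subgroup of $G(\Z)$ has open closure in $G(\Zh)$.
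\end{theorem}

For $l\geq1$, let $U_l$ be the closure in $G(\Zh)$ of the group generated by all the $\Lambda_i(l!)$. Each $\Lambda_i(l!)$ is finitely generated, and is Zariski dense in $H_i$ by Borel's density theorem. By (C4) and Theorem~\ref{thm:sa}, the group $U_l$ is open. Clearly $U_{l+1}\subseteq U_l$, and every element of $U_l$ is congruent to $I$ modulo $l!$. Choose a multiple $M_l$ of $(l+1)!$ such that
\begin{equation}\label{eq:Ml}
\{x\in G(\Zh):x\equiv I\bmod M_l\}\subseteq U_{l+1}\,,
\end{equation}
and let $R_l$ be the order of $\SL_{2d}(\cO/M_l\cO)$.

\begin{lemma}\label{lem:stage}
Let $\Gamma\in G(\Z)$ and $\xi\in G(\Zh)$ satisfy $\Gamma^{-1}\xi\in U_l$. There are types $i_t$ and elements $\lambda_t\in\Lambda_{i_t}(l!)$, for $1\leq t\leq R_l$, such that every choice of $\gamma_t\in\lambda_t\Lambda_{i_t}(M_l)$ satisfies
\[
(\Gamma\gamma_1\cdots\gamma_t)^{-1}\xi\in U_l\quad\text{for all }t\,,\qquad
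(\Gamma\gamma_1\cdots\gamma_{R_l})^{-1}\xi\in U_{l+1}\,.
\]
\end{lemma}

\begin{proof}
The reduction of $U_l$ modulo $M_l$ is a group of order at most $R_l$, generated by the reductions of the $\Lambda_i(l!)$. So we can write $\Gamma^{-1}\xi\equiv\lambda_1\cdots\lambda_{R_l}\bmod M_l$, where some factors may be trivial. The first claim holds because $\gamma_t\in U_l$, and the second follows from \eqref{eq:Ml}.
\end{proof}

We refer to a block of $R_l$ moves chosen in this way as \emph{stage $l$}.

\begin{theorem}\label{thm:general}
If there is a configuration for $\cP$, then there is $\Theta\in\Mat_d(K_\infty)$ with $\inf_{r\in\langle\cP\rangle}c_K(r\Theta)>0$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:base} with $U=U_1$, and take $\delta_0$ and $c$ from Proposition~\ref{prop:criterion}. Starting from $\Gamma_0=I$, perform the stages $1,2,3,\dots$ in order. By Lemma~\ref{lem:mixing}, the $j$th move can be chosen with $\delta_j=2^{-j}\delta_0$. From the beginning of stage $l$ onwards we have $\Gamma_j\equiv\xi\bmod l!$.

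Fix $r=u/v\in\langle\cP\rangle$. Then $\Gamma_j\equiv\xi\bmod uv$ for all large $j$, and the time \eqref{eq:time} tends to infinity with $|q|$. Proposition~\ref{prop:criterion} gives $c_K(r\Theta)\geq c^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Since $c_\Q(-\Theta)=c_\Q(\Theta)$, Theorem~\ref{thm:general} reduces Theorem~\ref{thm:main} to the following statement.

\begin{proposition}
For $K=\Q$ and $d=4$ there is a configuration for the set of all primes.
\end{proposition}

\begin{proof}
Let $F=\Q(\sqrt{13},\sqrt{17})$, with quadratic subfields
\[
F_1=\Q(\sqrt{13})\,,\qquad F_2=\Q(\sqrt{17})\,,\qquad F_3=\Q(\sqrt{221})\,.
\]
Identify $\Q^8$ with $F^2$.

\medskip\noindent\emph{The idempotents.}
Every prime splits in at least one of the three subfields. For $p\neq2,13,17$ this follows from the multiplicativity of the Legendre symbol. The primes $2$ and $13$ split in $F_2$, since $17\equiv1\bmod8$ and $17\equiv2^2\bmod13$. The prime $17$ splits in $F_1$, since $13\equiv8^2\bmod17$.

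For each $p$ choose such a subfield $F_i$, and let $\pi_p$ be a nontrivial idempotent of $F_i\otimes\Q_p$, acting on $F^2\otimes\Q_p$ by multiplication. It has rank $4$. If $F_i=\Q(\sqrt f)$, it equals $\frac12(1+\sqrt f\otimes x^{-1})$ for a root $x\in\Q_p$ of $x^2=f$. So it is integral for almost all $p$. Let $\pi_\infty$ be a nontrivial idempotent of $F_3\otimes\R$.

\medskip\noindent\emph{Conditions} (C1)--(C3).
For $i=1,2$, let $\tau_i$ be the nontrivial automorphism of $F/F_i$. Choose $\beta_i\in F_i$ of odd valuation at some prime which is inert in $F$. Then $\beta_i$ is not a norm from $F$, so
\[
\mathbb D_i=F\oplus F\mathbf j_i\,,\qquad \mathbf j_i^2=\beta_i\,,\qquad \mathbf j_ix=\tau_i(x)\mathbf j_i\quad(x\in F)
\]
is a quaternion division algebra over $F_i$. It splits at the real places because $F$ is totally real. Identify $F^2$ with $\mathbb D_i$ by $(x,y)\mapsto x+y\mathbf j_i$, which respects left multiplication by $F$. Let $H_i$ be the norm one group of $\mathbb D_i$, acting by left multiplication. Let $N_i$ be a nonzero multiple with integer coefficients of
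\[
z\mapsto\Nm_{F_i/\Q}(\operatorname{Nrd}z)^2.
\]

Condition (C1) holds since $\mathbb D_i$ is a division algebra. Left multiplication by $x\in F\otimes\Q_\nu$ multiplies $N_i$ by $\Nm_{F/\Q}(x)^2$, which gives (C2). Both $\tau_1$ and $\tau_2$ act nontrivially on $F_3$. Hence $\operatorname{Nrd}a_t=a_t\tau_i(a_t)=a_ta_{-t}=1$, which gives (C3).

\medskip\noindent\emph{Condition} (C4).
Every $x\in\GL_2(F)$ commutes with all the $\pi_\nu$. So $xH_ix^{-1}$, with a suitable multiple of $N_i\circ x^{-1}$, also satisfies (C1)--(C3). Let $G'$ be the algebraic group generated by all these conjugates. They are connected, so finitely many of them generate $G'$. It remains to show that $G'=\SL_8$.

Decompose $F^2\otimes\C=\bigoplus_\iota V_\iota$ into planes, indexed by the four embeddings $\iota$ of $F$. The complex Lie algebra $\mathfrak g'$ of $G'$ is normalised by $\prod_\iota\GL(V_\iota)$, the Zariski closure of $\GL_2(F)$. It contains $(F\otimes\C)\mathbf j_i$, and hence a nonzero element of $\operatorname{Hom}(V_{\iota\tau_i},V_\iota)$, for all $\iota$ and $i=1,2$. These spaces are irreducible under $\prod_\iota\GL(V_\iota)$, so they are contained in $\mathfrak g'$. Since $\tau_1$ and $\tau_2$ generate the Galois group of $F$, the algebra $\mathfrak g'$ contains the elementary matrices $E_{ab}$ and $E_{ba}$ for all edges $ab$ of a connected graph on eight vertices. These generate $\fsl_8(\C)$.
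\end{proof}

\section{Multiples of complex numbers}\label{sec:complex}
From now on $K$ is imaginary quadratic and $d=1$, so that $m=2$ and $G(\R)=\SL_2(\C)$. Let $F=\Q(\sqrt f)$ be a real quadratic field, and let $\cP$ be the set of primes which split in $F$. Any given prime lies in $\cP$ for a suitable choice of $F$.

\subsection{A configuration of Hermitian forms}

\begin{proposition}\label{prop:herm}
There is a configuration for $\cP$ in which every $H_i$ is the norm one group of a quaternion algebra over $\Q$, and the rational Lie algebras $\fh_i$ of the $H_i$ satisfy
\begin{equation}\label{eq:brackets}
\fsl_2(K)=\sum_{i,i'}[\fh_i,\fh_{i'}]\,.
\end{equation}
\end{proposition}

\begin{proof}
Identify $K^2$ with the field $E=KF$ using the basis $1,\sqrt f$. Then $F$ acts by rational matrices. Let $\pi_\nu$ be a nontrivial idempotent of $F\otimes\Q_\nu$. As before, $\pi_p$ is integral for almost all $p\in\cP$.

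Let $L=\Q(\omega)$, with $\omega^2\in\Q$, be the third quadratic subfield of $E$. Take a prime which is inert in both $K$ and $F$. It splits in $L$ into two primes, both inert in $E$. Choose $\beta\in L$ with valuation $1$ at one of them and $0$ at the other. Norms from $E$ have even valuation at both, so $\beta\Q^\times$ contains no such norm. Therefore
\[
\Phi(z)=\operatorname{Tr}_{L/\Q}\left(\omega\beta^{-1}\Nm_{E/L}(z)\right)
\]
does not vanish on $E\setminus\{0\}$. It satisfies
\[
\Phi(xz)=|x|^2\Phi(z)\quad(x\in K)\,,\qquad\Phi(xz)=\Nm_{F/\Q}(x)\Phi(z)\quad(x\in F)\,.
\]
The first identity says that $\Phi$ is a Hermitian form. The second shows that $\Phi^2$ satisfies (C2) and that $a_t$ preserves $\Phi$. In particular $\Phi$ is indefinite, so $H=\operatorname{SU}(\Phi)$ is the norm one group of an indefinite quaternion algebra over $\Q$. Thus $H$ and a multiple of $\Phi^2$ satisfy (C1)--(C3). So do their conjugates by elements of $E^\times$.

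Let $\theta$ be the nontrivial automorphism of $E/K$. Then
\[
\fsl_2(K)=K\sqrt f\oplus E\theta\,.
\]
The Lie algebra $\fh$ of $H$ is simple and contains $\sqrt f$. So $[\sqrt f,\fh]$ is a nonzero subspace of $\fh\cap E\theta$. Conjugation by $x\in E^\times$ acts on $E\theta$ as multiplication by $x/\theta(x)$. The $\Q$-span of these quotients is a subfield containing irrational elements of both $F$ and $L$, so it is $E$. Hence there are finitely many conjugates $\fh_i$ of $\fh$ whose sum contains $E\theta$. Now $[\fh_i,\fh_i]=\fh_i$, and the brackets $[y\theta,\theta]=y-\theta(y)$, $y\in E$, fill $K\sqrt f$. This proves \eqref{eq:brackets}, and with it (C4).
\end{proof}

We fix this configuration. For it, Lemma~\ref{lem:mixing} has a quantitative version.

\begin{lemma}\label{lem:count}
There is $C_0\geq2$ with the following property. Let $n\geq1$, $\lambda\in\Lambda_i$, $0<\delta\leq1/2$ and $T\geq C_0\log(n/\delta)$. Then $\lambda\Lambda_i(n)$ contains at least $(\delta/n)^{C_0}e^{2T}$ distinct $(\delta,T)$-moves of type $i$.
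\end{lemma}

\begin{proof}
Fix a Haar measure on $H_i(\R)\cong\SL_2(\R)$. The space $X_n=H_i(\R)/\Lambda_i(n)$ has volume $\ll n^8$. By Selberg's theorem and the Jacquet--Langlands correspondence \cite{Se,JL}, these spaces have a uniform spectral gap. So there are $\vartheta>0$ and a Sobolev norm $\operatorname{Sob}$ of fixed order such that, uniformly in $n$,
\[
\int_{X_n}\psi_1(x)\psi_2(a_{-T}x)\,dx=\frac{\int\psi_1\int\psi_2}{\operatorname{vol}X_n}+O\left(e^{-\vartheta T}\operatorname{Sob}(\psi_1)\operatorname{Sob}(\psi_2)\right);
\]
see \cite{Ra}. Take a smooth function $0\leq\varphi\leq1$ supported on $B_i(\delta)$, with $\int\varphi\gg\delta^3$ and with Sobolev norm at most $\delta^{-O(1)}$. Put
\[
\psi_1(x)=\sum_{\gamma\in\Lambda_i(n)}\varphi(x\gamma)\,,\qquad\psi_2(x)=\sum_{\gamma\in\lambda\Lambda_i(n)}\varphi(x\gamma)\,.
\]
The supports of the summands have bounded overlap, so these functions also have Sobolev norm at most $\delta^{-O(1)}$. For $C_0$ large, unfolding gives
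\[
\sum_{\gamma\in\lambda\Lambda_i(n)}\int_{H_i(\R)}\varphi(x)\varphi(a_{-T}x\gamma)\,dx\gg\delta^6n^{-8}.
\]
Only $(\delta,T)$-moves contribute. With $B=B_i(1/2)$, each contributes at most $\operatorname{vol}(B^2\cap a_TB^2a_{-T})\ll e^{-2T}$. Enlarging $C_0$ proves the lemma.
\end{proof}

\subsection{The lower bound for the dimension}

\begin{proposition}\label{prop:lower}
The set of $\alpha\in\C$ with $\inf_{r\in\langle\cP\rangle}c_K(r\alpha)>0$ has Hausdorff dimension at least $1$.
\end{proposition}

\begin{proof}
We repeat the proof of Theorem~\ref{thm:general}, inserting many freely chosen moves between the stages. Take $g_0$, $\xi\in U_1$, $\delta_0$ and $c$ as there. We may decrease $\delta_0$.

\medskip\noindent\emph{The schedule.}
Put $\delta_j=\delta_0/(2j^2)$ and $T_j=T_0+j$, where $T_0$ is so large that $T_j\geq C_0\log(j/\delta_j)$ for all $j\geq1$. Let stage $l$ begin at an index $J_l$, where
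\[
J_l\geq M_l\,,\qquad J_l\geq l(R_1+\dots+R_l)\,,\qquad J_{l+1}\geq J_l+R_l\,.
\]
Lemma~\ref{lem:count} supplies the $(\delta_j,T_j)$-moves required by Lemma~\ref{lem:stage}. We choose them by a fixed rule, as a function of the earlier moves.

Call the remaining indices \emph{free}. They have density one. If $j$ is free and the next stage is stage $l$, we allow any $(\delta_j,T_j)$-move of type $1$ in $\Lambda_1(l!)$. Such a move preserves the condition $\Gamma^{-1}\xi\in U_l$. We have $l!\leq j$, because $l!\leq M_{l-1}\leq J_{l-1}$ when $l\geq2$. So at least $(\delta_j/j)^{C_0}e^{2T_j}$ moves are allowed. Every resulting itinerary satisfies $\Gamma_j\to\xi$, and hence gives a number $\alpha$ with $c_K(r\alpha)\geq c^2$ for all $r\in\langle\cP\rangle$.

\medskip\noindent\emph{Separation.}
Choose a coordinate $\zeta$ on $\mathbb P^1(\C)$ with $V^+=0$ and $V^-=\infty$, so that $a_T\zeta=e^{-2T}\zeta$. Let $\cD=\{|\zeta|\leq1/2\}$. For small $\delta_0$, the move $\gamma_j$ maps $\cD$ into itself and multiplies distances in $\cD$ by $e^{-2T_j+O(\delta_j)}$. Thus $\Gamma_j$ multiplies them by a factor comparable to $e^{-2S_j}$. The number $\alpha$ is the image of $W=g^{-1}V^+$ under a fixed M\"obius map, and \eqref{eq:shadow} gives
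\begin{equation}\label{eq:W}
W=\Gamma_j\sigma_{j+1}h(S_j)^{-1}V^+\in\Gamma_j\cD\qquad\text{for all }j\,.
\end{equation}

Let $\gamma=\sigma a_T\sigma'$ and $\tilde\gamma=\tilde\sigma a_T\tilde\sigma'$ be allowed at a free index $j$, where $T=T_j$. Suppose that $\gamma\cD$ and $\tilde\gamma\cD$ are at distance less than $e^{-2T}$. Then $|\tilde\sigma^{-1}\sigma(0)|\ll e^{-2T}$, so $a_{-T}\tilde\sigma^{-1}\sigma a_T$ is bounded. Hence $\tilde\gamma^{-1}\gamma$ lies in a fixed finite subset of $\Lambda_1$. We can therefore select a nonempty set $\cS_j$ of allowed moves, for which the discs $\gamma\cD$ are $e^{-2T_j}$-separated, with
\[
\log\#\cS_j\geq2T_j-O(\log 2j)\,.
\]

\medskip\noindent\emph{The measure.}
At the free indices choose $\gamma_j\in\cS_j$ uniformly and independently, and let $\mu$ be the distribution of $W$. If two itineraries first differ at $j$, then $j$ is free. By \eqref{eq:W}, their points are at distance at least $c'e^{-2S_j}$, for a constant $c'>0$. So a set of diameter less than $c'e^{-2S_j}$ has measure at most
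\[
\prod_{j'\leq j,\ j'\text{ free}}(\#\cS_{j'})^{-1}\leq e^{-2S_j(1-o(1))}.
\]
Here we used that $S_j\sim j^2/2$ and that the free indices have density one. Since $S_{j+1}/S_j\to1$, the mass distribution principle finishes the proof.
\end{proof}

\subsection{The upper bound for the dimension}
This part follows the entropy argument of \cite{EKL,EK}. Let $p$ be a prime which does not split in $K$, so that $K_p=K\otimes\Q_p$ is a field. Put
\[
G_S=\SL_2(\C)\times\SL_2(K_p)\,,\qquad\Gamma_S=\SL_2(\cO[1/p])\,,\qquad Y=G_S/\Gamma_S\,.
\]
Let $A$ be the product of the diagonal subgroups of $\SL_2(\R)$ and $\SL_2(\Q_p)$. It contains
\[
\mathbf a_t=\left(\diag(e^t,e^{-t}),I\right)\qquad\text{and}\qquad\mathbf b=\left(I,\diag(p,p^{-1})\right).
\]
We need the following case of a theorem of Einsiedler and Lindenstrauss \cite[Theorem 1.1]{EL}. Their rank one alternative does not occur for the group $G$ itself, since $G$ is $\Q$-almost simple and $A$ has rank two.

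\begin{theorem}\label{thm:EL}
An $A$-invariant ergodic probability measure on $Y$ satisfies at least one of the following:
\begin{enumerate}
\item It has zero entropy with respect to $\mathbf a_1$.
\item It is invariant under a finite index subgroup of $G_S$.
\item It is supported on a closed orbit $x\mathbf L(\R\times\Q_p)\Gamma_S$, where $x\in G_S$ and $\mathbf L$ is a proper reductive $\Q$-subgroup of $G$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:entropy}
Let $Z\subseteq Y$ be compact and invariant under the flow $\mathbf a_t$, with $\mathbf bZ\subseteq Z$. The topological entropy of $\mathbf a_1$ on $Z$ is at most $2$.
\end{lemma}

\begin{proof}
Otherwise, by the variational principle, $Z$ carries a flow-invariant probability measure $\mu$ of entropy greater than $2$. All the measures $\mathbf b^k_*\mu$ have the same entropy. Entropy is affine, and it is upper semicontinuous on the invariant measures on $Z$ (see \cite[Section 9]{EKL} and \cite{EK}). So a limit of their Ces\`aro averages is also $\mathbf b$-invariant and has entropy greater than $2$. Average it over the maximal compact subgroup of $A$ and pass to an ergodic component. We obtain a compactly supported $A$-ergodic measure of entropy greater than $2$.

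This rules out the first case of Theorem~\ref{thm:EL}. The second is impossible because the orbits of $\SL_2(\C)$ are unbounded. In the third, the real Lie algebra of $x\mathbf Lx^{-1}$ is a proper reductive subalgebra of $\fsl_2(\C)$ containing $\diag(1,-1)$. Its intersections with the upper and the lower nilpotent subalgebras have the same real dimension. This dimension is at most one, since those two subalgebras generate $\fsl_2(\C)$. So $\mathbf a_1$ expands at most one direction along the orbit, by the factor $e^2$. The entropy is then at most $2$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:upper}
If $p$ does not split in $K$, then $\dim_H\cE_p\leq1$.
\end{proposition}

\begin{proof}
It is enough to fix $c>0$ and treat the set $\cE$ of those $\alpha$ with $c_K(p^k\alpha)>c^2$ for all $k\geq0$. To $(x_\infty,x_p)\Gamma_S\in Y$ attach the lattice
\[
\left\{x_\infty w\,:\,w\in\cO[1/p]^2,\ x_pw\in(\cO\otimes\Z_p)^2\right\}\subseteq\C^2.
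\]
By Mahler's criterion, the set $Y_c$ on which all nonzero vectors of this lattice have norm at least $c$ is compact. Put
\[
\mathbf u(z)=\left(\begin{pmatrix}1&-z\\0&1\end{pmatrix},I\right),\qquad y_\alpha=\mathbf u(\alpha)\Gamma_S\,.
\]
The lattice of $\mathbf a_t\mathbf b^ky_\alpha$ consists of the vectors
\[
\left(e^tp^{-k}(b-p^{2k}\alpha q),\ e^{-t}p^kq\right),\qquad b,q\in\cO\,.
\]
Fix $\alpha\in\cE$ and $k\geq0$. For large $|q|$, the product of the coordinates has modulus greater than $c^2$. For the finitely many other $q$, the first coordinate of a nonzero vector tends to infinity with $t$, uniformly in $b$, because $\alpha\notin K$. So $\mathbf a_t\mathbf b^ky_\alpha\in Y_c$ for all large $t$. Consequently, as $t\to\infty$, the point $\mathbf a_ty_\alpha$ approaches the compact set
\[
Z=\left\{y\in Y\,:\,\mathbf a_t\mathbf b^ky\in Y_c\text{ for all }t\in\R,\ k\geq0\right\},
\]
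to which Lemma~\ref{lem:entropy} applies.

Use the metric on $Y$ induced by a right invariant metric on $G_S$. Fix $\varepsilon>0$ and a small $\rho>0$. By a Bowen set we mean a set whose image under $\mathbf a_t$ has diameter at most $\rho$ for $0\leq t\leq T$. For some large $T$, a bounded neighbourhood $Z'$ of $Z$ is covered by at most $e^{(2+\varepsilon)T}$ Bowen sets. The set $\cE$ is a countable union of sets $\cE'$, each of which has a time $t_0$ such that $\operatorname{diam}\cE'\leq\rho e^{-2t_0}$ and $\mathbf a_ty_\alpha\in Z'$ for all $\alpha\in\cE'$ and $t\geq t_0$.

Partition $\cE'$ according to the Bowen sets visited at the times $t_0+jT$, for $0\leq j<n$. There are at most $e^{(2+\varepsilon)nT}$ parts. If $\alpha$ and $\alpha'$ lie in the same part, then $\mathbf a_ty_\alpha$ and
\[
\mathbf a_ty_{\alpha'}=\mathbf u\left(e^{2t}(\alpha'-\alpha)\right)\mathbf a_ty_\alpha
\]
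are $\rho$-close for $t_0\leq t\leq t_0+nT$. The displacement starts small and varies continuously. If $\rho$ is small compared to the injectivity radius near $Z$, it follows that $|\alpha-\alpha'|\ll e^{-2nT}$. Hence $\dim_H\cE'\leq1+\varepsilon/2$, and $\varepsilon$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
The set in the first part is contained in $\cE_p$ for every $p\in\cP$. By Chebotarev's theorem, $\cP$ contains a prime which is inert in $K$. So the first part follows from Propositions~\ref{prop:lower} and~\ref{prop:upper}. For the second part, choose $F$ in which $p$ splits and apply the same two propositions.
\end{proof}

\subsection{Littlewood's inequality on a cone}
For a single prime, Theorem~\ref{thm:sa} can be replaced by a computation with commutators, as in the Solovay--Kitaev method.

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Choose $F$ with $p\in\cP$. By \eqref{eq:brackets}, there are matrices $Y_t,Z_t$ with entries in $\cO$, for $1\leq t\leq6$, each lying in one of the $\fh_i$, such that the brackets $[Y_t,Z_t]$ form a $\Q$-basis of $\fsl_2(K)$. Fix $l_0\geq0$ such that their $\Z_p$-span contains $p^{l_0}\fsl_2(\cO\otimes\Z_p)$.

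Let $l\geq2$, and let $x\in G(\Z_p)$ satisfy $x\equiv I\bmod p^{2l+l_0}$. We claim that $x$ is congruent modulo $p^{3l-1}$ to a product of $24$ elements of $\bigcup_i\Lambda_i(p^l)$. Indeed, since $\det x=1$, there are $x_t\in\Z_p$ with
\[
x\equiv I+p^{2l}\sum_{t=1}^6x_t[Y_t,Z_t]\mod p^{3l}.
\]
For an integral matrix $X$ we have $\exp(p^lX)\equiv I+p^lX\bmod p^{2l-1}$. So the group commutator of $\exp(p^lx_tY_t)$ and $\exp(p^lZ_t)$ is congruent to $I+p^{2l}x_t[Y_t,Z_t]$ modulo $p^{3l-1}$. The product of these six commutators is congruent to $x$. By strong approximation for $H_i$ \cite[Theorem 7.12]{PR}, the group $\Lambda_i$ is dense in $H_i(\Q_p)\cap G(\Z_p)$. This proves the claim.

Put $l_1=2l_0+4$ and $l_{n+1}=\lfloor(3l_n-1-l_0)/2\rfloor$ for $n\geq1$. Then $l_{n+1}\geq\frac54l_n$. Use Lemma~\ref{lem:base} to get $\xi\equiv I\bmod p^{2l_1+l_0}$, and take $\delta_0$ and $c$ from Proposition~\ref{prop:criterion}. We construct an itinerary in blocks of $24$ moves so that
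\[
\Gamma_{24(n-1)}\equiv\xi\mod p^{2l_n+l_0}\qquad\text{for all }n\geq1\,.
\]
For the $n$th block, apply the claim to $x=\Gamma_{24(n-1)}^{-1}\xi_p$ and $l=l_n$. By Lemma~\ref{lem:count}, each of the $24$ factors is congruent modulo $p^{3l_n}$ to a $(\delta_j,T_j)$-move, where
\[
\delta_j=2^{-j}\delta_0\,,\qquad T_j=C_0\log\left(p^{3l_n}/\delta_j\right)\ll l_n\,.
\]
Since $3l_n-1\geq2l_{n+1}+l_0$, the construction continues.

The moves of the $n$th block are congruent to $I$ modulo $p^{l_n}$. So $\Gamma_j\equiv\xi\bmod p^{l_n}$ for $24(n-1)\leq j\leq24n$. The $l_n$ grow geometrically, so $S_{24n}\leq Cl_n$ for a constant $C$. Therefore
\[
\Gamma_j\equiv\xi\bmod p^k\qquad\text{whenever }S_j\leq s<S_{j+1}\text{ and }k\leq s/C\,.
\]
Apply Proposition~\ref{prop:criterion} with $u=p^k$ and $v=1$. The time \eqref{eq:time} is at least $\log|q|$. Hence the resulting number $\alpha$ satisfies $|q|\,\|p^k\alpha q\|\geq c^2$ whenever $k\leq C^{-1}\log|q|$. This is the theorem, with $\varepsilon=C^{-1}\log p$.
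\end{proof}

\end{document}
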